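\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}{Definition}[section]
\newenvironment{dem}{\noindent\textbf{Proof}\par\nopagebreak}{\hfill$\Box$\par\medskip}

\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\me}{\hat{\mu}_{\mathrm{ess}}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Ver}{\mathrm{Ver}}

\title{The effective Bogomolov problem on abelian varieties:\\
a short proof with a single prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small {\sc R\'esum\'e.} Nous donnons une preuve courte de la minoration de
Galateau pour le minimum essentiel. Elle repose sur un d\'eterminant
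d'interpolation et sur un seul nombre premier de bonne r\'eduction. Elle vaut
pour toute vari\'et\'e ab\'elienne sur $\Qb$ et en toute codimension.

\bigskip

{\sc Abstract.} We give a short proof of Galateau's lower bound for the
essential minimum. It rests on an interpolation determinant and on a single
prime of good reduction. It works for every abelian variety over $\Qb$ and in
every codimension, and it lowers the exponent of the logarithm.}

\section{Introduction}

This article concerns the quantitative Bogomolov problem: how small can the
heights of a Zariski dense set of points be, on a subvariety of an abelian
variety?

Let $A$ be an abelian variety of dimension $g$ over a number field, and $L$ an
ample symmetric line bundle on $A$. Degrees and the N\'eron--Tate height
$\hat h$ refer to $L$. Points and subvarieties are taken over $\Qb$.

\begin{defn}
The essential minimum $\me(V)$ of an irreducible subvariety $V$ is the infimum
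of the $\epsilon>0$ for which $V(\epsilon)=\{x\in V:\hat h(x)\le\epsilon\}$ is
Zariski dense in $V$.
\end{defn}

By the theorems of Ullmo \cite{Ull} for curves in their Jacobians and of Zhang
\cite{Zha} in general, only torsion translates of abelian subvarieties have
essential minimum zero. David and Philippon \cite{DP} bounded $\me(V)$ from
below by a negative power of $\deg(V)$, when $V$ is not a translate of an
abelian subvariety. Uniformity in $A$, for bounded degree, is a different
question; see \cite{LLY} and its references. Here $A$ is fixed, and the sharp
dependence on $V$ involves the following invariant.

\begin{defn}
Let $V\subsetneq A$ be irreducible. Its obstruction index $\omega(V)$ is the
least degree of an irreducible hypersurface of $A$ containing $V$. We call $V$
transverse if it lies in no translate of a proper abelian subvariety.
\end{defn}

In a torus, Amoroso and David \cite{AD} proved that the essential minimum of a
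transverse variety is at least $1/\omega(V)$, up to logarithmic factors.
Galateau's abelian analogue reads as follows (we quote the arXiv version of
\cite{Gal1}).

\begin{thm}\label{galateau}
Suppose that the reduction of $A$ has $p$-rank $0$ or $g$ at a set of primes of
positive density. Then every transverse $V\subsetneq A$ of codimension
$r\le2$ satisfies
\[
\me(V)\ge\frac{C(A)}{\omega(V)}\big(\log(3\deg V)\big)^{-\lambda(r)},
\qquad \lambda(r)=\big(16(2r)^{r+1}\big)^r,
\]
where $C(A)>0$ depends only on $A$ with its line bundle.
\end{thm}

Its proof uses formal groups, the slope method, a zero lemma and a descent.
Following Amoroso \cite{Amo}, Galateau \cite{Gal2} then simplified the zero
lemma and reached every codimension, with exponent $(5g(r+1))^{r+1}$. That
proof keeps the descent and assumes a positive density of ordinary primes. For
tori, Amoroso and Viada \cite{AV1} replaced the zero lemma and the descent by a
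geometric induction, with the help of the lower bound of Chardin and Philippon
\cite{CP} for Hilbert functions.

\subsection*{Results}

We prove the following statement, which makes no assumption on the reductions
of $A$ or on the codimension.

\begin{thm}\label{main}
There is a constant $C(A)>0$, depending only on $(A,L)$, such that every
transverse $V\subsetneq A$ of codimension $r$ satisfies
\[
\me(V)\ge\frac{C(A)}{\omega(V)}\big(\log(3\omega(V))\big)^{-\kappa(r)},
\qquad \kappa(r)=\prod_{j=1}^{r}(2j^2+2j+1)-1 .
\]
\end{thm}

We have $\kappa(1)=4$ and $\kappa(2)=64$, whereas $\lambda(1)=64$ and
$\lambda(2)=2^{20}$. Moreover $\omega(V)$ is at most a constant times $\deg(V)$
(Corollary~\ref{hilbert}). So Theorem~\ref{main} contains
Theorem~\ref{galateau}.

The proof has no derivations, formal groups, slopes, zero lemma or descent. It
does not use the bound of Chardin and Philippon, nor any information on the
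distribution of primes. We take for granted B\'ezout's theorem, the product
formula, and the basic theory of abelian varieties \cite{Mum} and abelian
schemes.

\subsection*{Plan of the article}

Section 2 contains the observation which makes the type of reduction
irrelevant. If $q$ is a power of $p$, the $q^{2b}$ points of $q$-torsion of an
abelian scheme of dimension $b$ impose only $q^b$ linear conditions on
functions modulo $p^{1/q}$.

Section 3 proves three elementary estimates for Hilbert functions. In Section 4
we bound an interpolation determinant on a union of torsion translates of a
variety $X$. We apply Section 2 to $A/\Stab(X)$ rather than to $A$, which is
why one fixed prime serves for every $X$. Taking powers of forms replaces the
usual vanishing with multiplicity. In Section 5 we choose the parameters and
conclude.

The general scheme, a comparison of Hilbert functions followed by an induction
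on varieties containing $V$, is that of Amoroso and of Amoroso and Viada
\cite{Amo,AV1,AV2}. Galateau and Mart\'inez \cite{GM} have used it to count
torsion points on subvarieties of abelian varieties. Other borrowed ideas are
credited where they occur.

\subsection*{Constants}

Replacing $L$ by a power changes heights and degrees by constant factors. We may
thus assume that $L$ gives a projectively normal embedding
$A\subset\mathbb{P}^n$. Let $R=\bigoplus_e R_e$ be the homogeneous coordinate
ring of $A$, so that $\dim R_e=e^g\deg(A)/g!$ for $e\ge1$. Since
$[2]^*L\simeq L^{\otimes4}$, the map $[2]$ is given by quartic forms
$F=(F_0,\dots,F_n)$ with no common zero on $A$. If $h$ is the Weil height on
$\mathbb{P}^n$, then $h-\hat h$ is bounded on $A$.

We fix once and for all a prime $p$ such that, at every place above $p$, the
closure $\mathcal{A}$ of $A$ in $\mathbb{P}^n$ is an abelian scheme, and the
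$F_i$ have integral coefficients and no common zero on $\mathcal{A}$. This
excludes only finitely many primes.

The constants $c_1,\dots,c_5\ge1$, and those implied by $\ll$ and $\gg$, depend
only on these data. In Section 5 we take a constant $C_0$ which is large with
respect to the $c_i$.

\section{A $p$-adic lemma on torsion points}

In this section we count the conditions that torsion points impose on
functions, without estimating the distances between these points. Let $v$ be a
place of $\Qb$ above $p$, with $|p|_v=1/p$. Its valuation ring
$\Oo\subset\Qb$ is henselian, with residue field $\Fb$. Let $q>1$ be a power of
$p$.

We recall one classical fact \cite[Exp.~VII$_{\mathrm A}$, 4.3]{SGA}. Let $G$
be a flat commutative group scheme over a ring of characteristic $p$, and
$\Fr:G\to G^{(q)}$ its relative $q$-Frobenius. Then there is a homomorphism
$\Ver:G^{(q)}\to G$, the Verschiebung, such that $\Ver\circ\Fr=[q]$.

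\begin{lem}\label{key}
Let $\mathcal{B}$ be an abelian scheme of relative dimension $b$ over $\Oo$ and
$\mathcal{U}$ an open subscheme. Let
$\beta_1,\dots,\beta_m\in\mathcal{U}(\Oo)$ have the same image under $[q]$.
Then there are $w_1,\dots,w_{q^b}\in\Oo^m$ such that, for every regular
function $u$ on $\mathcal{U}$,
\[
\big(u(\beta_1),\dots,u(\beta_m)\big)\in
\Oo w_1+\dots+\Oo w_{q^b}+p^{1/q}\Oo^m .
\]
\end{lem}

\begin{dem}
Take $G=\mathcal{B}\otimes\Oo/p$, and let $Q\subset G^{(q)}$ be the
scheme-theoretic fibre of $\Ver$ over the point $[q]\beta_1\in G(\Oo/p)$. Over
$\Fb$, the isogenies $[q]$ and $\Fr$ have degrees $q^{2b}$ and $q^b$, so $\Ver$
has degree $q^b$. Thus $Q$ is proper and quasi-finite, hence finite, over
$\Oo/p$. By Nakayama's lemma, its ring of functions is generated by $q^b$
elements as a module. The same holds for $Q'=Q\cap\mathcal{U}^{(q)}$, which is
open and closed in $Q$.

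The points $\Fr(\beta_j)$ belong to $Q'(\Oo/p)$. If $u^{(q)}$ is the base change
of $u$ to $\mathcal{U}^{(q)}$, the definition of $\Fr$ gives
\[
u(\beta_j)^q=u^{(q)}\big(\Fr(\beta_j)\big)\quad\text{in }\Oo/p .
\]
So all the vectors $(u(\beta_j)^q)_j$ lie in one submodule of $(\Oo/p)^m$ with
$q^b$ generators, obtained by evaluating the functions on $Q'$. We conclude by
applying the inverse of the ring isomorphism $\Oo/p^{1/q}\to\Oo/p$,
$z\mapsto z^q$.
\end{dem}

\noindent\textbf{Remark} For ordinary reduction $\Ver$ is \'etale, and the proof
shows that the $q$-torsion points fall into $q^b$ classes modulo $p^{1/q}$. For
$q=p$ this is the estimate used in \cite{Gal1,Gal2}. In general $Q$ is not
\'etale, but only its degree matters.

\section{Hilbert functions}

This section contains the geometric part of the proof. For a subset $Y$ of
$\mathbb{P}^n$, let $H_Y(e)$ be the dimension of the space of forms of degree
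$e$ modulo those which vanish on $Y$.

\subsection{Growth on an irreducible variety}

We count forms by their leading Taylor exponents, as in the theory of
Newton--Okounkov bodies (see \cite{KK}).

\begin{lem}\label{growth}
Let $X\subset\mathbb{P}^n$ be an irreducible variety of dimension $d\ge1$ over
an algebraically closed field. Then $H_X$ is non-decreasing, and
$H_X(3dte)\ge t^dH_X(e)$ for all integers $e,t\ge1$.
\end{lem}

\begin{dem}
Choose affine coordinates centred at a smooth point of $X$, of which $d$ are
local parameters on $X$. To a polynomial which is non-zero on $X$, attach the
lexicographically least exponent in its Taylor series. Let
$E_e\subset\mathbb{N}^d$ be the set obtained from the polynomials of degree at
most $e$. Gaussian elimination gives $|E_e|=H_X(e)$. The set $E_e$ contains $0$
and the unit vectors, and $E_e+E_{e'}\subset E_{e+e'}$. In particular $H_X$ is
non-decreasing.

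Choose $a_1,\dots,a_d\in E_e$ with $|\det(a_1,\dots,a_d)|$ maximal. By Cramer's
rule, every point of $E_e$ has coordinates in $[-1,1]$ in this basis. Hence the
$t^d$ sets
\[
E_e+3(t_1a_1+\dots+t_da_d),\qquad t_i\in\{0,\dots,t-1\},
\]
are disjoint. They all lie in $E_{3dte}$.
\end{dem}

\begin{cor}\label{hilbert}
Let $X\subsetneq A$ be irreducible, of dimension $d\ge1$ and codimension $k$.
Then:
\begin{itemize}
\item[(a)] $H_X(e)\ll\deg(X)\,e^d$ for $e\ge1$;
\item[(b)] $H_X(e)\gg\omega^ke^d$ for integers $1\le\omega\le\omega(X)$ and
$e\ge3g\omega$.
\end{itemize}
In particular, $\omega(X)^k\ll\deg(X)$.
\end{cor}

\begin{dem}
Letting $t\to\infty$ in the lemma gives $H_X(e)\le(3de)^d\deg(X)/d!$, which is
(a).

If a non-zero element of $R_j$ vanishes on $X$, then $\omega\le j\deg(A)$. So if
$j\ge0$ is the largest integer less than $\omega/\deg(A)$, we have
\[
H_X(\omega)\ge H_X(j)=\dim R_j\gg(j+1)^g\gg\omega^g .
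\]
With $t=\lfloor e/(3d\omega)\rfloor\gg e/\omega$, the lemma gives
$H_X(e)\ge t^dH_X(\omega)$, and (b) follows.
\end{dem}

\noindent\textbf{Remark} Part (a) is a weak form of Chardin's bound \cite{Cha}.
Its proof holds over any algebraically closed field.

\subsection{Unions of translates}

We need a version of the base locus which behaves well under translation.

\begin{defn}
Let $V\subset A$ and $D\ge1$. Consider all translates of the zero sets in $A$ of
elements of $R_D$. We write $Z_D(V)$ for the intersection of those which contain
$V$.
\end{defn}

Thus a form of degree $D$ which vanishes on $V+a$ vanishes on $Z_D(V)+a$.

Every translate of $Z_D(V)$ is cut out in $A$ by forms of degree $D+1$. Indeed,
let $t_a$ be a translation and $f\in R_D$. By the theorem of the square,
$L^{\otimes(D+1)}\otimes t_a^*L^{\otimes(-D)}\simeq t_{-Da}^*L$, and this bundle
has no base point. The products of its sections with $t_a^*f$ are forms of
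degree $D+1$ which cut out the zero set of $t_a^*f$. In particular,
$Z_{D+1}(V)\subset Z_D(V)$.

\begin{prop}\label{union}
Let $V\subsetneq A$ be irreducible and $D\ge\omega=\omega(V)$. Let $X\supset V$
be an irreducible component of $Z_D(V)$, of dimension $d\ge1$ and codimension
$k\ge1$. If $W$ is a union of $m$ distinct translates of $X$ and $\nu\ge6gmD$,
then
\[
H_W(\nu)\ge c_1^{-1}\,m\,(\omega/D)^k\deg(X)\,\nu^d .
\]
\end{prop}

\begin{dem}
Put $Z=Z_D(V)$. Suppose that $X+a\subset Z$. Then $V\subset Z-a$, so
$Z\subset Z-a$ by the definition of $Z$. The decreasing chain of closed sets
$Z+ja$ ($j\ge0$) is stationary, hence $Z+a=Z$. Therefore
\[
\{a\in A: X+a\subset Z\}=\Stab(Z),
\]
and every translate of $X$ which lies in $Z$ is a component of $Z$.

Let $N$ be the number of these translates. By B\'ezout's theorem, the sum of
$\deg(Y)(D+1)^{\dim Y}$ over the components $Y$ of a closed set does not
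increase when we intersect the set with a hypersurface of degree $D+1$.
Starting from $A$, we get
\[
N\deg(X)\le\deg(A)(D+1)^k .
\]

We can choose $m'\ge m/N$ components $X+a_i$ of $W$ with the $a_i$ distinct
modulo $\Stab(Z)$. For $i\ne j$ we have $X+a_i\not\subset Z+a_j$, so some form
of degree $D+1$ vanishes on $X+a_j$ and not on $X+a_i$. Let $P_i$ be the product
of these forms over $j\ne i$. Its degree is at most $2mD\le\nu/2$. If
$\sum_iP_if_i$ vanishes on $W$, then each $f_i$ vanishes on the irreducible
variety $X+a_i$. Since $\omega(X+a_i)\ge\omega$, Corollary~\ref{hilbert}(b)
gives
\[
H_W(\nu)\ge\sum_{i=1}^{m'}H_{X+a_i}(\nu-\deg P_i)\gg\frac mN\,\omega^k\nu^d .
\]
The bound for $N$ finishes the proof.
\end{dem}

\subsection{Powers of a space of forms}

The last estimate is an instance of Macaulay's method of leading monomials.

\begin{lem}\label{powers}
Let $S$ be a graded quotient of a polynomial ring in $n+1$ variables over a
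field. Let $U\subset S_e$ be a subspace of codimension $\rho$, and $T\ge1$ an
integer. The products $fu^T$, with $f\in S_{nT}$ and $u\in U$, span a subspace
$U'$ of codimension at most $\rho\dim S_{nT}$ in $S_{T(e+n)}$.
\end{lem}

\begin{dem}
Order the monomials of each degree lexicographically. Call a monomial $M$ of
degree $e$ standard if its image in $S_e/U$ is not a linear combination of
smaller monomials. Define standard monomials $M'$ of degree $nT$ in the same
way, using the space $S_{nT}$. There are $\rho$ of the first kind and
$\dim S_{nT}$ of the second.

A monomial of degree at least $(n+1)T$ is divisible by the $T$-th power of a
variable. So every monomial of degree $T(e+n)$ can be written $M'M^T$, with
$\deg M'=nT$ and $\deg M=e$. If $M'$ is not standard, then $M'M^T$ is a
combination of smaller monomials. If $M$ is not standard, some $u\in U$ equals
$M$ plus smaller terms. Expanding $M'u^T$ then shows that $M'M^T$ is a
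combination of smaller monomials modulo $U'$. Hence the $M'M^T$ with both $M$
and $M'$ standard span $S_{T(e+n)}/U'$.
\end{dem}

\section{The interpolation determinant}

We now bound one determinant from above and from below. For a place $v$ and a
vector of coordinates $y$, let $|y|_v$ be the largest absolute value of a
coordinate. For $f_1,\dots,f_H\in R_\nu$ and $y_1,\dots,y_H\in A$, put
\[
\|\det(f_i(y_j))\|_v=|\det(f_i(y_j))|_v\prod_j|y_j|_v^{-\nu}.
\]
This does not depend on the choice of coordinates. A form is called
$v$-integral if its coefficients are.

\subsection{Upper bound at the places above $p$}\label{upper}

Let $X\subsetneq A$ be irreducible, of dimension $d\ge1$ and codimension $k$.
Let $q>1$ be a power of $p$. Put
\[
\pi:A\to B=A/\Stab(X),\qquad b=\dim B,\qquad W=X+\pi^{-1}(B[q]).
\]
Then $W$ is the union of exactly $m=q^{2b}$ translates of $X$.

Fix $v$ and $\Oo$ as in Section 2. In this subsection coordinates are normalized
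by $|y|_v=1$. The $v$-integral forms of degree $e$ define a free $\Oo$-module
$\mathcal{R}_e\subset R_e$ of rank $\dim R_e$. Good reduction passes to
quotients \cite[\S1]{ST}, so $B$ extends to an abelian scheme $\mathcal{B}$ over
$\Oo$. By the N\'eron property, $\pi$ extends to $\mathcal{A}\to\mathcal{B}$.
This map is proper and dominant, hence surjective.

\begin{lem}\label{small}
Let $e\ge1$. There is a non-empty open subset $\Omega$ of the special fibre of
$\mathcal{A}$ with the following property. If $\tau\in A$ reduces into $\Omega$,
then $\mathcal{R}_e$ has a direct summand $U$ of corank $\ll q^b\deg(X)\,e^d$
such that
\[
|f(y)|_v\le p^{-1/q}\qquad\text{for all } f\in U,\ y\in W+\tau .
\]
\end{lem}

\begin{dem}
The translates of $X$ form a family over $B$. More precisely, let
$Y\subset A\times B$ be the image of $X\times A$ under
$(x,a)\mapsto(x+a,\pi(a))$. It is an irreducible variety, and its fibre over
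$\pi(a)$ is the set $X+a$. Its generic fibre $Y_\eta$ is geometrically reduced,
because the characteristic is zero. So $Y_\eta$ becomes a translate of $X$ over
an algebraic closure of $\Qb(B)$.

Let $\Lambda$ be the local ring of $\mathcal{B}$ at the generic point $\zeta$ of
its special fibre. It is a valuation ring of $\Qb(B)$, being the union of the
corresponding discrete valuation rings over number fields. Fix a basis of
$\mathcal{R}_e$ and consider the $\Lambda$-module which it generates in
$H^0(Y_\eta,L^{\otimes e})$. Extract from the basis a minimal generating set
$\varphi_1,\dots,\varphi_s$ of this module. The $\varphi_i$ are linearly
independent on $Y_\eta$ over $\Qb(B)$: dividing a relation by a coefficient of
least valuation would contradict minimality. By Corollary~\ref{hilbert}(a) and
the remark after it,
\[
s\ll\deg(X)\,e^d .
\]

Each basis element $f$ equals $\sum_iu_{f,i}\varphi_i$ on $Y_\eta$, with
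$u_{f,i}\in\Lambda$. Let $\mathcal{U}$ be an open neighbourhood of $\zeta$ on
which these finitely many functions are regular. Since $Y$ is irreducible,
\begin{equation}\label{family}
f(y)=\sum_{i=1}^su_{f,i}(\pi(a))\,\varphi_i(y)
\qquad\text{whenever } \pi(a)\in\mathcal{U},\ y\in X+a .
\end{equation}

Let $\beta_1,\dots,\beta_m$ be the points of $\pi(\tau)+B[q]$. We require that
they all reduce into $\mathcal{U}$, that is, $\beta_j\in\mathcal{U}(\Oo)$. As
$\pi$ is surjective on the special fibres, which are irreducible, this
condition defines a non-empty open set $\Omega$. Lemma~\ref{key} gives vectors
$w_l=(w_{l,j})_j\in\Oo^m$ and scalars $\alpha_{i,l}(f)\in\Oo$ with
$u_{f,i}(\beta_j)\equiv\sum_l\alpha_{i,l}(f)w_{l,j}$ modulo $p^{1/q}$.

A point $y\in W+\tau$ lies in the fibre of $Y$ over some $\beta_j$, and then
(\ref{family}) gives
\[
f(y)\equiv\sum_{i=1}^s\sum_{l=1}^{q^b}\alpha_{i,l}(f)\,w_{l,j}\,\varphi_i(y)
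\pmod{p^{1/q}} .
\]
Extend the $\alpha_{i,l}$ from the basis to linear forms on $\mathcal{R}_e$. The
congruence then holds for every $f\in\mathcal{R}_e$. Let $U$ be the common
kernel of these $sq^b$ linear forms. The quotient $\mathcal{R}_e/U$ is a
finitely generated submodule of $\Oo^{sq^b}$, so it is free of rank at most
$sq^b$.
\end{dem}

\begin{prop}\label{padic}
Let $T\ge1$ be an integer and $\nu>nT$ a multiple of $T$. Suppose that
\[
H\ge c_2\,q^b\,T^k\deg(X)\,\nu^d .
\]
Then for every place $v$ above $p$, all $v$-integral forms $f_1,\dots,f_H$ of
degree $\nu$ and all $y_1,\dots,y_H\in W$,
\[
\|\det(f_i(y_j))\|_v\le p^{-HT/(2q)} .
\]
\end{prop}

\begin{dem}
Write $\nu=T(e+n)$ and take $\Omega$ from Lemma~\ref{small}. We first move the
points by a general translation. The determinant $\Delta=\det(t_{y_j}^*f_i)$ is
a global section of the line bundle $\bigotimes_jt_{y_j}^*\Oo_{\mathcal A}(\nu)$
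on $\mathcal{A}$. Its norm at $\tau\in\mathcal{A}(\Oo)$ is
$\|\det(f_i(y_j+\tau))\|_v$.

We may assume $\Delta\ne0$. All the data are defined over a discrete valuation
ring, and the special fibre is integral. So $\Delta=z\Delta_0$, where $z\in\Oo$
and the global section $\Delta_0$ is not identically zero on the special fibre.
By Hensel's lemma, there is a $\tau$ whose reduction lies in $\Omega$ and is not
a zero of $\Delta_0$. For this $\tau$,
\begin{equation}\label{maximum}
\|\det(f_i(y_j))\|_v\le|z|_v=\|\det(f_i(y_j+\tau))\|_v .
\end{equation}

Let $U$ be the summand given by Lemma~\ref{small}, and $\rho$ its corank. Apply
Lemma~\ref{powers} to its image in $S=\bigoplus_j\mathcal{R}_j\otimes\Fb$. By
Nakayama's lemma, $\mathcal{R}_\nu$ is generated by products $fu^T$, with
$f\in\mathcal{R}_{nT}$ and $u\in U$, together with at most
\[
\rho\dim R_{nT}\ll q^b\deg(X)\,e^d\,T^g\le q^b\,T^k\deg(X)\,\nu^d
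\]
other elements. For a suitable $c_2$, this number is at most $H/2$.

By multilinearity, $\det(f_i(y_j+\tau))$ is an $\Oo$-linear combination of
determinants whose rows come from $H$ distinct generators. In each of them, at
least $H/2$ rows come from products $fu^T$, and each such row is divisible by
$p^{T/q}$. Together with (\ref{maximum}), this proves the proposition.
\end{dem}

\subsection{The stretched embedding and the lower bound}

With the monomials of degree $\nu$, the difference $h-\hat h$ would cost
$O(\nu)$. We reduce the cost to $O(\log\nu)$ by using the map
$y\mapsto(y,[2]y,[4]y,\dots)$. This iterates Laurent's stretched embedding
\cite{Lau}. Bases of this kind, with the same logarithmic error, are due to
Baker \cite{Bak} and Looper \cite{Loo}.

\begin{prop}\label{liouville}
Let $\Sigma\subset A$ be a non-empty set on which $\hat h\le\epsilon$. Let
$\nu\ge2$ and $H=H_\Sigma(\nu)$. There are a place $v$ above $p$, $v$-integral
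forms $f_1,\dots,f_H$ of degree $\nu$ and points $y_1,\dots,y_H\in\Sigma$ such
that
\[
\log\|\det(f_i(y_j))\|_v\ge-H(\nu\epsilon+c_3\log\nu).
\]
\end{prop}

\begin{dem}
Let $\phi$ be the endomorphism $f\mapsto f\circ F$ of $R$. By the
Nullstellensatz, there is a constant $e_*$ such that $R_{e+4}=R_e\,\phi(R_1)$
for all $e\ge e_*$. Hence $R_{e+4e'}=R_e\,\phi(R_{e'})$ for $e\ge e_*$. If
$\nu\ge e_*+4$, write $\nu=e_0+4\nu'$ with $e_*\le e_0<e_*+4$, and repeat with
$\nu'$. We obtain
\[
R_\nu=R_{e_0}\,\phi(R_{e_1})\cdots\phi^J(R_{e_J}),\qquad
\sum_l4^le_l=\nu,\qquad\sum_le_l\ll\log\nu .
\]
So $R_\nu$ is spanned by the products $\prod_lM_l\circ F^l$, where $M_l$ is a
monomial of degree $e_l$ and $F^l$ is the $l$-th iterate of $F$. These products
are integral at every place above $p$. By the definition of $H$, we can choose
$f_1,\dots,f_H$ among them, and $y_1,\dots,y_H\in\Sigma$, with
$\delta=\det(f_i(y_j))\ne0$.

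Take a number field $K$ containing all the data, and put
$n_v=[K_v:\mathbb{Q}_v]/[K:\mathbb{Q}]$. For each place $v$ of $K$, let
\[
\delta_v=|\delta|_v\prod_{j,l}|F^l(y_j)|_v^{-e_l}.
\]
Expanding the determinant gives $\delta_v\le1$ at the finite places and
$\delta_v\le H!$ at the infinite ones. Above $p$ we have $|F(y)|_v=|y|_v^4$ on
$A$, so $\delta_v=\|\det(f_i(y_j))\|_v$. By the product formula,
\[
-\sum_{v\mid p}n_v\log\delta_v\le\log H!+\sum_{j,l}e_l\,h([2^l]y_j)
\le H(\nu\epsilon+c_3\log\nu),
\]
since $h([2^l]y_j)\le4^l\epsilon+O(1)$ and $H\ll\nu^g$. As
$\sum_{v\mid p}n_v=1$, one of the places above $p$, extended to $\Qb$, has the
required property.
\end{dem}

\section{Choice of the parameters and conclusion}

Let $V\subsetneq A$ be transverse, of codimension $r$, and put
$\omega=\omega(V)$. A point is not transverse, so $\dim V\ge1$. We show that if
$\me(V)$ is small, then $Z_D(V)$ loses a dimension along $V$ each time $D$ is
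multiplied by a suitable factor. This cannot happen $r$ times.

\subsection{Choice of the parameters}

For an integer $D\ge\omega$ and $1\le k\le r$, put
\[
\theta=D/\omega,\qquad t=\lceil C_0\log(3D)\rceil,\qquad
\Phi_k(D)=\big\lceil C_0\,D\,(\theta t)^{2k(k+1)}\big\rceil .
\]

\begin{prop}\label{step}
Let $X\supset V$ be an irreducible component of $Z_D(V)$ of codimension
$k\ge1$. If $X\subset Z_{\Phi_k(D)}(V)$, then $\me(V)\ge1/\Phi_k(D)$.
\end{prop}

\begin{dem}
We use the notation of \ref{upper}. Since $V$ is transverse, $X$ is not a
translate of an abelian subvariety. So $\dim\Stab(X)<d$, that is, $b\ge k+1$.

Let $q$ be the least power of $p$ such that $q^{b-k}\ge c_1c_2(\theta t)^k$. Put
$m=q^{2b}$ and $T=qt$. Then
\begin{equation}\label{choice}
q^b\ge c_1c_2(\theta T)^k,
\end{equation}
and in particular $T\le m$. Let $\nu$ be the least multiple of $T$ with
$\nu\ge6nmD$. The minimality of $q$ gives $q^{b-k}\le p^gc_1c_2(\theta t)^k$.
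Since $b\le(k+1)(b-k)$, we obtain
\begin{equation}\label{size}
\nu\le7nmD\le c_4\,D\,(\theta t)^{2k(k+1)}\le\Phi_k(D),
\end{equation}
where $c_4$ does not depend on $C_0$, and we take $C_0\ge c_4$.

Let $\epsilon>\me(V)$. By Poincar\'e reducibility, we can lift $B[q]$ to a set
$\Gamma$ of $m$ torsion points of $A$. Then $W=X+\Gamma$. Put
$\Sigma=V(\epsilon)+\Gamma$, a subset of $W$ on which $\hat h\le\epsilon$. A
form of degree $\nu$ which vanishes on $\Sigma$ vanishes on $V+\Gamma$, hence on
$Z_\nu(V)+\Gamma$. This set contains $W$, by the hypothesis and (\ref{size}).
So $H_\Sigma(\nu)=H_W(\nu)$. By Proposition~\ref{union} and (\ref{choice}),
\[
H_\Sigma(\nu)\ge c_1^{-1}q^{2b}\theta^{-k}\deg(X)\,\nu^d
\ge c_2\,q^b\,T^k\deg(X)\,\nu^d .
\]

We may therefore apply Proposition~\ref{padic} to the determinant given by
Proposition~\ref{liouville}. As $T/q=t$, the two bounds give
\[
\tfrac12\,t\log p\le\nu\epsilon+c_3\log\nu .
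\]
By (\ref{size}) and $\theta\le D$, we have $c_3\log\nu\le c_5(t/C_0+\log t)$,
with $c_5$ independent of $C_0$. Since $t\ge C_0$, this is at most $t/4-1$ once
$C_0$ is large enough in terms of $c_5$. Hence $\nu\epsilon\ge1$, and
$\epsilon\ge1/\Phi_k(D)$.
\end{dem}

\subsection{Iteration}

From now on $C_0$ is fixed, and the implied constants may depend on it.

\medskip
\noindent\textbf{Proof} (of Theorem~\ref{main})

The variety $V$ lies in an irreducible hypersurface of degree $\omega$. By
Corollary~\ref{hilbert}(a), $H_V(e)\ll\omega e^{g-1}$, whereas
$\dim R_e\gg e^g$. So there is an integer $D_0$ with $\omega\le D_0\ll\omega$
and $Z_{D_0}(V)\ne A$. Put $D_j=\Phi_j(D_{j-1})$ for $1\le j\le r$.

Let $k_j$ be the least codimension of a component of $Z_{D_j}(V)$ containing
$V$. Then
\[
1\le k_0\le k_1\le\dots\le k_r\le r .
\]
If $j\ge1$ is the least index with $k_j\le j$, then $k_{j-1}=k_j=j$. A component
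$X\supset V$ of $Z_{D_j}(V)$ of codimension $j$ is thus also a component of
$Z_{D_{j-1}}(V)$. Proposition~\ref{step} gives
\[
\me(V)\ge1/D_j\ge1/D_r .
\]

It remains to bound $D_r$. Put $\ell=\log(3\omega)$ and $\kappa(0)=0$, and
suppose that $D_{j-1}\ll\omega\,\ell^{\kappa(j-1)}$. Then
$\log(3D_{j-1})\ll\ell$, and so
\[
D_j\ll\omega\,\ell^{\kappa(j-1)+2j(j+1)(\kappa(j-1)+1)}
=\omega\,\ell^{\kappa(j)} .
\]
By induction $D_r\ll\omega\,\ell^{\kappa(r)}$, which proves the theorem.
\hfill$\Box$

\medskip
\noindent\textbf{Remark} The bounds of \cite{Gal1,Gal2} were motivated by the
abelian Zilber--Pink conjecture. A proof of that conjecture is announced in
\cite{OAI}. We know only the abstract of that preprint, and have not compared
its methods with ours.

\begin{thebibliography}{Gal08b}

\bibitem[Amo07]{Amo} F. Amoroso, \emph{Bogomolov on tori revisited}, preprint,
2007.

\bibitem[AD03]{AD} F. Amoroso and S. David, \emph{Minoration de la hauteur
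normalis\'ee dans un tore}, J. Inst. Math. Jussieu 2 (2003), 335--381.

\bibitem[AV09]{AV1} F. Amoroso and E. Viada, \emph{Small points on subvarieties
of a torus}, Duke Math. J. 150 (2009), 407--442.

\bibitem[AV12]{AV2} F. Amoroso and E. Viada, \emph{Small points on rational
subvarieties of tori}, Comment. Math. Helv. 87 (2012), 355--383.

\bibitem[Bak06]{Bak} M. Baker, \emph{A lower bound for average values of
dynamical Green's functions}, Math. Res. Lett. 13 (2006), 245--257.

\bibitem[Cha89]{Cha} M. Chardin, \emph{Une majoration de la fonction de Hilbert
et ses cons\'equences pour l'interpolation alg\'ebrique}, Bull. Soc. Math.
France 117 (1989), 305--318.

\bibitem[CP99]{CP} M. Chardin and P. Philippon, \emph{R\'egularit\'e et
interpolation}, J. Algebraic Geom. 8 (1999), 471--481.

\bibitem[DP02]{DP} S. David and P. Philippon, \emph{Minorations des hauteurs
normalis\'ees des sous-vari\'et\'es de vari\'et\'es ab\'eliennes II}, Comment.
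Math. Helv. 77 (2002), 639--700.

\bibitem[Gal08a]{Gal1} A. Galateau, \emph{Le probl\`eme de Bogomolov effectif
sur les vari\'et\'es ab\'eliennes}, arXiv:0805.2663; Algebra Number Theory 4
(2010), 547--598.

\bibitem[Gal08b]{Gal2} A. Galateau, \emph{Une minoration du minimum essentiel
sur les vari\'et\'es ab\'eliennes}, arXiv:0807.0171; Comment. Math. Helv. 85
(2010), 775--812.

\bibitem[GM17]{GM} A. Galateau and C. Mart\'inez, \emph{A bound for the torsion
on subvarieties of abelian varieties}, arXiv:1710.04577.

\bibitem[KK12]{KK} K. Kaveh and A. G. Khovanskii, \emph{Newton--Okounkov bodies,
semigroups of integral points, graded algebras and intersection theory}, Ann. of
Math. 176 (2012), 925--978.

\bibitem[Lau83]{Lau} M. Laurent, \emph{Minoration de la hauteur de
N\'eron--Tate}, S\'eminaire de th\'eorie des nombres, Paris 1981--82, Progr.
Math. 38, Birkh\"auser, 1983, 137--151.

\bibitem[LLY26]{LLY} A. Lin, F. Lu and J. W. Yap, \emph{Uniform height gaps in
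arbitrary characteristics}, arXiv:2610.11905.

\bibitem[Loo24]{Loo} N. R. Looper, \emph{Arakelov--Green's functions for
dynamical systems on projective varieties}, arXiv:2404.06981.

\bibitem[Mum70]{Mum} D. Mumford, \emph{Abelian varieties}, Oxford University
Press, 1970.

\bibitem[Ope26]{OAI} OpenAI, \emph{The abelian Zilber--Pink conjecture},
preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[SGA3]{SGA} M. Demazure and A. Grothendieck (eds.), \emph{Sch\'emas en
groupes I}, Lecture Notes in Math. 151, Springer, 1970.

\bibitem[ST68]{ST} J.-P. Serre and J. Tate, \emph{Good reduction of abelian
varieties}, Ann. of Math. 88 (1968), 492--517.

\bibitem[Ull98]{Ull} E. Ullmo, \emph{Positivit\'e et discr\'etion des points
alg\'ebriques des courbes}, Ann. of Math. 147 (1998), 167--179.

\bibitem[Zha98]{Zha} S. Zhang, \emph{Equidistribution of small points on abelian
varieties}, Ann. of Math. 147 (1998), 159--165.

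\end{thebibliography}

\end{document}
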